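\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\CC}{\mathcal C}
\newcommand{\GG}{\mathcal G}
\newcommand{\LL}{\mathcal L}
\newcommand{\VV}{\mathcal V}
\newcommand{\til}{\widetilde}
\newcommand{\ep}{\epsilon}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title[Cannon-Thurston maps without a lower curvature bound]{Ending Laminations and Cannon-Thurston Maps without a Lower Curvature Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{57K32, 20F67 (Primary); 53C20, 20F65 (Secondary)}

\begin{abstract}
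Mj proved that a Kleinian closed surface group without parabolics has a Cannon-Thurston map whose fibers are given by its ending laminations. We prove this for every complete metric on $S\times\R$ that has curvature at most $-1$, has no parabolics, and satisfies the conclusion of the Margulis lemma. The curvature need not be bounded below, and the critical exponent may be infinite.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of Results}
Let $S$ be a closed oriented surface of genus at least two with a fixed hyperbolic metric. Write $G=\pi_1(S)$ and $S^1=\partial\til S$. The following theorem is due to Cannon and Thurston \cite{CT} for fibers of closed manifolds, to Minsky \cite{Min94} in bounded geometry, and to Mj in general.

\begin{theorem}[\cite{Mj14a,Mj14b}]\label{mj}
Let $G$ act freely and properly on $\mathbb H^3$ by orientation-preserving isometries, without parabolics. Then an equivariant map $\til S\to\mathbb H^3$ extends continuously to $S^1$. The extension identifies two distinct points exactly when they bound a leaf of an ending lamination or are vertices of one of its complementary polygons.
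\end{theorem}

Cusped surfaces are treated in the appendix to \cite{Mj14b} by Das and Mj, and all finitely generated Kleinian groups in \cite{Mj17}. These proofs use the bi-Lipschitz model of \cite{Min10,BCM}. For general actions on hyperbolic spaces the extension need not exist \cite{BR}. Dular \cite{Dul} has shown that it can fail for a closed surface group acting on a high-dimensional $\mathbb H^n$ with positive injectivity radius. Minsky and Wang \cite{MW} show that the usual descriptions of ending laminations also cease to agree outside dimension three.

We stay in dimension three and let the curvature vary. Let $M=S\times\R$ carry a complete Riemannian metric of sectional curvature at most $-1$. Let $X$ be its universal cover, and let $\iota:\til S\to X$ be the lift of $S\times\{0\}\subset M$. We say that $M$ has \emph{no parabolics} if every nontrivial element of $G$ has an axis in $X$. An end of $M$ is \emph{degenerate} if each of its neighborhoods meets a closed geodesic.

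\begin{defn}\label{marg}
$M$ satisfies the \textbf{Margulis condition} if for each $L$ there is $\ep>0$ such that, for all $g,h\in G$ and $x\in X$, the inequalities $d(x,gx)\le L$ and $d(x,hx)\le\ep$ imply $gh=hg$.
\end{defn}

This holds if the injectivity radius of $M$ is bounded below. It also holds if $G$ has finite critical exponent, and hence if the Ricci curvature is bounded below (Lemma \ref{entropy}).

\begin{theorem}\label{main}
Let $M=S\times\R$ be complete, of sectional curvature at most $-1$, and without parabolics. Assume that $M$ satisfies the Margulis condition.
\begin{enumerate}
\item The map $\iota$ extends continuously to a map $\til S\cup S^1\to X\cup\partial X$.
\item Each degenerate end has a minimal filling ending lamination, the limit of a sequence of simple curves whose geodesics have bounded length and exit that end.
\item Two distinct points of $S^1$ have the same image if and only if they are the end-points of a leaf of one of these laminations, or vertices of a complementary ideal polygon of one of them.
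\end{enumerate}
\end{theorem}

Hyperbolic manifolds homotopy equivalent to $S$ are products \cite{Bon}, so Theorem \ref{main} contains Theorem \ref{mj}. Its proof uses neither that theorem nor a model manifold. It also goes beyond pinched curvature. Example \ref{tunnel} gives manifolds to which it applies and in which orbits grow doubly exponentially. Their universal covers are not equivariantly quasi-isometric to any manifold of pinched curvature.

One would like to have the theorem with the Margulis condition deleted. We have not been able to prove or disprove that statement. The condition is used for a single value of $L$, which depends only on the genus, and only in Lemmas \ref{proj} and \ref{cluster}.

\subsection{Outline and Applications}
The difficulty caused by unbounded curvature is the following. In a hyperbolic manifold, a path of bounded length makes bounded progress in the curve graph. Here a path of length one may cross arbitrarily many pleated surfaces that are far apart in the curve graph. So $X$ has no Lipschitz projection to the curve graph, and we cannot retract $X$ onto a ladder as in \cite{Mj14a}.

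\medskip
\noindent\textbf{Scheme of proof of Theorem \ref{main}:}

Step 1) We construct the ending laminations and a geodesic $(\beta_i)$ in the curve graph converging to them. Pleated surfaces along the $\beta_i$ give a sweepout $f:\til S\times\R\to X$.

Step 2) We show that short paths in $X$ create no essential shortcuts (Proposition \ref{adjacent}). The pre-image of such a path may meet very many levels of the sweepout, but it meets each level in boundedly many places. It therefore has linear growth in the curve graph of the once-marked surface. A connected set of linear growth in a hyperbolic graph cannot make a detour. This is the main step.

Step 3) We deduce that the vertical rays $t\mapsto f(p,t)$ converge uniformly (Theorem \ref{vertical}). Both the existence of the Cannon-Thurston map and the description of its fibers then follow by separation arguments.

\medskip
Several ingredients come from earlier work. The projection to short curves is Minsky's \cite{Min00}, and the proof of Lemma \ref{proj} is a finite form of Thurston's uniform injectivity argument \cite{Thu}. Wrapping is due to Calegari and Gabai \cite{CG}; we follow the approach of Soma \cite{Som} (see also \cite{Bow10}). Coning off subsurface groups is modeled on Mj's graph metric \cite{Mj14a}, and Lemma \ref{peg} is related to his graph quasiconvexity and to \cite{Bow13}. The use of the marked curve graph comes from \cite{KLS,LMS}, and Step 3 adapts an argument of Kapovich and Rafi \cite{KR}. The final appeal to a loxodromic fixed point is taken from \cite{Mj14b}.

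\medskip
\noindent\textbf{Applications:} The limit set of $G$ in $\partial X$ is locally connected, and the action on it is topologically conjugate to that of a Kleinian group on its limit set (Corollary \ref{rigid}).

\medskip
\noindent\textbf{Organization of the paper:} Section \ref{prelim} collects preliminaries and Section \ref{lam} constructs the laminations. Section \ref{graph} proves the convergence of vertical rays. Section \ref{ct} completes the proof and gives the application and examples.

\section{Preliminaries}\label{prelim}

Until Section \ref{examples}, $M$ is as in Theorem \ref{main}. The letter $C$ denotes a constant depending only on $M$ and on fixed choices; it may change from line to line. It never depends on the parameter $K$ of Section \ref{graph}.

\subsection{Hyperbolic Metric Spaces}
Fix $o\in\iota(\til S)$ and a visual metric on $\overline X=X\cup\partial X$. The visual diameter of a geodesic tends to zero as its distance from $o$ tends to infinity.

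For $h\in G\setminus\{1\}$ with translation length $|h|$, put
\[
T(h)=\{x: d(x,hx)\le |h|+1\}.
\]
We use the following consequences of the CAT$(-1)$ inequality. The set $T(h)$ is convex, and if $|h|\ge1$ it lies within $C$ of the axis. A point moved at most $L$ by $h$ lies within $L+C$ of $T(h)$. The set of all such points is convex and is compact modulo $\langle h\rangle$. Also, by properness, the loops of length at most $L$ that meet a given compact subset of $M$ represent only finitely many conjugacy classes.

We write $\omega(x,h)=\bigcup_{j\in\Z}h^j[x,hx]$. Each point of $\omega(x,h)$ is moved at most $d(x,hx)$ by $h$. Gromov products are written $(y|y')_m$.

\begin{lemma}\label{growth}
Given $\delta$, $c$ and $N$, there is $R$ with the following property. Let $m$ be a vertex of a $\delta$-hyperbolic graph. Let $y_0,\dots,y_n$ be distinct vertices with $d(y_k,y_{k+1})\le c$ and $(y_0|y_n)_m\le c$. Suppose that for each $\rho\geq 0$ at most $N(\rho+1)$ of them lie within $\rho$ of $m$. Then some $y_k$ lies within $R$ of $m$.
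\end{lemma}

\begin{proof}
We may assume $n\ge1$. For small $a=a(\delta)>0$, the chain inequality used to construct visual metrics \cite[Chapter 7]{GH} gives
\[
e^{-ac}\le e^{-a(y_0|y_n)_m}\le 2\sum_k e^{-a(y_k|y_{k+1})_m}\le 2e^{ac}\sum_k e^{-a\,d(m,y_k)}.
\]
If all $y_k$ are at distance at least $R$ from $m$, the last sum is at most $\sum_{\rho\ge R}N(\rho+1)e^{-a\rho}$. This bounds $R$.
\end{proof}

\begin{lemma}[{\cite[Proposition 3.1]{Bow14}}]\label{guess}
Suppose that for each pair of vertices $u,u'$ of a connected graph we are given a connected subgraph $\Gamma(u,u')$ containing them. Assume that $\Gamma(u,u')$ always lies within $c$ of $\Gamma(u,u'')\cup\Gamma(u'',u')$, and that it has diameter at most $c$ when $d(u,u')\le1$. Then the graph is hyperbolic, and $\Gamma(u,u')$ is at bounded Hausdorff distance from every geodesic joining $u$ to $u'$. The constants depend only on $c$.
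\end{lemma}

\begin{lemma}\label{lift}
Let $f:\til S\times\R\to X$ be proper and of degree $\pm1$, and let $\omega$ be an arc from $x$ to $x'$. Then some component of $f^{-1}(\omega)$ meets both $f^{-1}(x)$ and $f^{-1}(x')$.
\end{lemma}

\begin{proof}
Otherwise there is a relatively compact open set $O$ that contains $f^{-1}(x)$, misses $f^{-1}(x')$, and has frontier disjoint from $f^{-1}(\omega)$. The degree of $f|_O$ is then constant along $\omega$. But it is $\pm1$ at $x$ and $0$ at $x'$.
\end{proof}

\subsection{Curve Graphs}
A \emph{curve} is an isotopy class of essential simple closed curves, usually represented by its geodesic in $S$. The curve graph $\CC(S)$ is hyperbolic \cite{MM}. Its boundary is the space of minimal filling laminations, and if $\beta_i$ converges to a boundary point $\lambda$, then every Hausdorff accumulation point of the $\beta_i$ contains $\lambda$ \cite{Kla}. A boundary point can be joined by a geodesic to any vertex and to any other boundary point \cite[Lemma 5.14]{Min10}.

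Every closed geodesic in $S$ contains an essential simple loop. Hence the curves that meet a given closed geodesic at most $n$ times form a subset of $\CC(S)$ whose diameter is bounded in terms of $n$.

Define a graph $\CC$ as follows. A vertex is a pair $u=(\beta,U)$, where $\beta$ is a curve and $U$ is the closure of a component of the complement of its pre-image in $\til S$. Distinct vertices $(\beta,U)$ and $(\beta',U')$ are adjacent if $\beta,\beta'$ are equal or disjoint and $U\cap U'\neq\emptyset$. This graph does not depend on the hyperbolic metric. By \cite[Theorem 7.1]{KLS} it is the curve graph of $S$ with one marked point, on which $G$ acts by point-pushing. So $\CC$ is hyperbolic \cite{MM}, say $\delta$-hyperbolic, and the action is acylindrical \cite{Bow08}.

The projection $\CC\to\CC(S)$ is $1$-Lipschitz, and the fiber over $\beta$ is the tree dual to $\beta$. Given any hyperbolic metric on $S$ and a point $q\in\til S$, a path in $\CC(S)$ lifts to $\CC$ by choosing components that contain $q$. We call this a \emph{vertical lift through $q$}. We write $H_u$ for the stabilizer of $u=(\beta,U)$. It is the fundamental group of a component of $S$ cut along $\beta$, and it contains all roots of its nontrivial elements.

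\begin{lemma}\label{acyl}
If $h\neq1$ fixes a vertex $w$ of $\CC$, then $(y|hy)_w\le C$ for every vertex $y$. In particular, the vertices fixed by $h$ are within $C$ of each other.
\end{lemma}

\begin{proof}
If $(y|hy)_w\ge r$, then $(y|h^jy)_w\ge r-j\delta$ for $j\geq 1$. Thus $h,\dots,h^n$ fix $w$, and they move the point of $[w,y]$ at distance $r-n\delta$ from $w$ by an amount bounded in terms of $\delta$ alone. These elements are distinct, so acylindricity bounds $r$.
\end{proof}

\subsection{Pleated Surfaces and Wrapping}
Fix a small Margulis constant $\ep_0\le1$ for hyperbolic surfaces. Choose $L_0\ge2$ so that the following holds on closed hyperbolic surfaces of genus at most twice that of $S$: each point lies on an essential loop of length at most $L_0/2$, and each point of the $\ep_0$-thick part lies on two non-commuting loops of length at most $L_0$. Recall that a shortest essential loop at a point is simple. Let $\ep\le\ep_0$ be given by the Margulis condition for $L=L_0$.

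The next lemma is Thurston's spinning construction.

\begin{lemma}\label{pleat}
Let $F$ be a closed oriented surface of genus at least two, and let $\pi_1(F)$ act on a complete CAT$(-1)$ space $Y$. Let $\beta$ be a multicurve on $F$. Suppose that the elements representing its components have axes in $Y$, and that distinct lifts to $\til F$ correspond to axes with no common end-point. Then there are a hyperbolic metric $\sigma$ on $F$ and an equivariant $1$-Lipschitz map $(\til F,\sigma)\to Y$ that takes each lift of $\beta$ isometrically onto its axis. The image of a complementary region lies within $C$ of the union of the geodesics joining end-points of its boundary axes.
\end{lemma}

\begin{proof}
Cut $F\setminus\beta$ into ideal triangles spiraling to $\beta$. Each lifted triangle determines an ideal triangle in $Y$. Map the boundary of the ideal triangle of $\mathbb H^2$ to it, isometrically on each side, so that points on a common horocycle at a vertex go to points on a common horosphere. By the CAT$(-1)$ inequality this map is $1$-Lipschitz. It extends to a $1$-Lipschitz map of the whole triangle by \cite{LS}. Make these choices equivariantly, and glue the triangles with the shears for which the maps agree.

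The holonomy of the horocyclic foliation around a component of $\beta$ is the shift of a Busemann function, which is the translation length in $Y$. So the completion has geodesic boundary of that length, and the map extends to an isometry from each lifted boundary line onto its axis. Glue the two sides of $\beta$ so that the maps agree. The last assertion holds because each point of an ideal triangle is near a side.
\end{proof}

The hypotheses hold for every multicurve on $S$ when $Y=X$, since $G$ acts properly. We call the resulting map, or its quotient $(S,\sigma)\to M$, a \emph{pleated surface}. It \emph{realizes} each component of $\beta$. Its \emph{short curves} are the curves of $\sigma$-length at most $L_0$.

\begin{lemma}\label{compact}
For each compact $E\subset M$, the pleated surfaces that meet $E$ all lie in one compact set.
\end{lemma}

\begin{proof}
A hyperbolic surface homeomorphic to $S$ is a connected union of boundedly many pieces, each either of bounded diameter or a component of the $\ep_0$-thin part. If the image of a thin component meets a given compact set, then its core belongs to a finite set of conjugacy classes. The image then lies in the compact set of points that carry a loop of length at most $\ep_0$ in one of these classes. Apply this to one piece after another.
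\end{proof}

Let $H\le G$ and $N=X/H$. Any finite set of distinct primitive closed geodesics in $N$ becomes a link of simple closed geodesics after a small, compactly supported perturbation of the metric. We always take the perturbation so small that the curvature stays below $-1/2$, lengths change by a factor less than $\sqrt2$, and the geodesics move a distance less than $1$. We call the result a \emph{geodesic link}. Distances below are measured in the original metric.

\begin{lemma}\label{wrap}
Let $\Delta\subset N$ be a geodesic link. Let $F\subset N\setminus\Delta$ be a closed oriented surface of genus at least two that is $\pi_1$-injective in $N\setminus\Delta$ and has nontrivial image in $H$. Then there are a hyperbolic metric on $F$ and a $2$-Lipschitz map $\phi:F\to N$ that is a uniform limit of maps homotopic to the inclusion in $N\setminus\Delta$.

In particular, $\phi(F)$ meets every proper ray that starts on $\Delta$ and has odd intersection number with $F$.
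\end{lemma}

\begin{proof}
Let $Y$ be the completion of the universal cover of $N\setminus\Delta$ in the perturbed metric. It is obtained by adding a family of uniformly separated geodesic lines, around which the angle is infinite. A branched cover of a Riemannian manifold of curvature at most $\kappa\le0$, branched along totally geodesic submanifolds of codimension two, is locally CAT$(\kappa)$ if its tangent cones are CAT$(0)$ \cite{All}. (For constant curvature see \cite[Lemma 1.2]{Som}.) Here the singular tangent cones are products of a line with a cone of infinite angle, so this applies.

The circle of normal directions to $\Delta$ unwraps to a line in $Y$, which is contractible. Hence maps into $Y$ can be pushed off the added lines by an arbitrarily small homotopy, equivariantly if the group acts freely and properly on the source. In particular $Y$ is simply connected, so it is CAT$(-1/2)$, and $N\setminus\Delta$ is aspherical.

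Choose $a\in\pi_1(F)$ that represents a simple curve and is nontrivial in $H$. There is an equivariant Lipschitz map $Y\to X$, so $a$ has positive stable length and has an axis $A\subset Y$. Suppose that $gA$ is asymptotic to $A$ for some $g\in\pi_1(F)$. If $A$ is an added line, then $gA=A$, and $g$ commutes with $a$ because the stabilizer of that line is $\Z^2$. Otherwise choose $y\in A$ off the added lines. Replace $a$ by its inverse if necessary so that it translates toward the common end-point, and let $a'=ga^{\pm1}g^{-1}$ do the same. Then $a^{-n}a'a^{n}y\to ay$. The action is free and properly discontinuous off the added lines, so $a'=a$. In both cases $g\in\langle a\rangle$.

So Lemma \ref{pleat} applies to $Y$, rescaled. Project the resulting map to $N$ to obtain $\phi$. Pushing off the added lines gives the approximating maps, and these are homotopic to the inclusion by asphericity. Each of them meets a ray as in the statement, and therefore so does $\phi$.
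\end{proof}

\section{Laminations}\label{lam}

\subsection{Short Curves}
Let $P\subset\CC(S)$ be the set of curves whose geodesic in $M$ has length at most $L_0$. For a curve $\beta$, let $\Pi(\beta)\subset P$ be the set of short curves of all pleated surfaces that realize $\beta$.

\begin{lemma}\label{proj}
The set $\Pi(\beta)$ has diameter at most $C$.
\end{lemma}

\begin{proof}
Let $\phi:(\til S,\sigma)\to X$ and $\phi':(\til S,\sigma')\to X$ realize $\beta$. It is enough to find a nontrivial element of $G$ whose length is bounded in both metrics. By the collar lemma, its geodesic then meets the short curves of both surfaces a bounded number of times.

Parametrize a lift of $\beta$ by arc length in the two metrics, as $q(t)$ and $q'(t)$, so that $\phi q(t)=\phi'q'(t)$. Let $k_t$ and $k'_t$ be nontrivial elements of least displacement at $q(t)$ and $q'(t)$. They are primitive and move $\phi q(t)$ by at most $L_0$. Suppose that some nontrivial element moves $\phi q(t)$ by at most $\ep$. It then commutes with both $k_t$ and $k'_t$. So $k'_t=k_t^{\pm1}$, and we are done.

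Otherwise both geodesics stay in the $\ep$-thick parts of their surfaces. These are covered by a bounded number of discs of diameter $\ep/2$. By the pigeonhole principle there are bounded integers $0\le t<t'$ and elements $g,g'$ with
\[
d_\sigma(gq(t),q(t'))\le\ep/2,\qquad d_{\sigma'}(g'q'(t),q'(t'))\le\ep/2 .
\]
Both elements are nontrivial, since $t'-t\ge1$. The element $g^{-1}g'$ moves $\phi q(t)$ by at most $\ep$, so $g=g'$. This element has bounded length in both metrics.
\end{proof}

Disjoint curves are realized by a common pleated surface, so $\Pi$ is coarsely Lipschitz. Also $\beta\in\Pi(\beta)$ for $\beta\in P$. It follows that $P$ is quasiconvex, and that
\begin{equation}\label{near}
d(\beta,\gamma)\le C\,d(\beta,P)+C\qquad\text{for all }\gamma\in\Pi(\beta).
\end{equation}

Bounded subsets of $P$ are finite. Indeed, a path in $\CC(S)$ gives a chain of pleated surfaces, each meeting the next. By Lemma \ref{compact}, the geodesics in $M$ of all the curves in a bounded set therefore lie in one compact set.

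\subsection{Ending Laminations}

\begin{prop}\label{ends}
Suppose that the positive end of $M$ is degenerate.
\begin{enumerate}
\item There is a sequence $\alpha_n\in P$ whose geodesics exit this end.
\item After passing to a subsequence, $\alpha_n$ converges to some $\lambda^+\in\partial\CC(S)$.
\item If $(\beta_i)$ is a geodesic ray converging to $\lambda^+$, then pleated surfaces realizing $\beta_i$ exit the positive end.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Choose a geodesic link $\Delta$ with one component that has a point in $S\times(n,\infty)$. Apply Lemma \ref{wrap} to a surface $S\times\{t\}$ above $\Delta$, and to the vertical ray going up from that point. We obtain a point of $S\times(n,\infty)$ on a loop of length at most $L_0$ that represents a curve $\alpha_n$. The set of points carrying such a loop in the class $\alpha_n$ is compact and connected, and it contains the geodesic. Only finitely many of these sets meet a given compact set. So they exit the positive end.

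(2) The $\alpha_n$ leave every finite subset of $P$, so they tend to infinity in $\CC(S)$. The geodesics $[\alpha_0,\alpha_n]$ stay near $P$, whose bounded subsets are finite. A diagonal argument gives a convergent subsequence.

(3) Let $E\supset S\times\{0\}$ be compact. A pleated surface that meets $E$ has a short curve in a finite set depending only on $E$. By \eqref{near}, if a curve is near $P$ and far enough from $\alpha_0$, then no surface realizing it meets $E$. For large $i$ and $n\gg i$, this applies to every vertex of a geodesic from $\beta_i$ to $\alpha_n$. The corresponding chain of pleated surfaces joins the geodesic of $\beta_i$ to that of $\alpha_n$ outside $E$.
\end{proof}

If the negative end is degenerate, we obtain $\lambda^-$ in the same way. By (3), $\lambda^+\neq\lambda^-$. We shall see in Section \ref{fibers} that these laminations do not depend on the choices.

If neither end is degenerate, then $G$ acts cocompactly on a quasiconvex set. In that case $\iota$ is a quasi-isometric embedding and Theorem \ref{main} is immediate. So we assume from now on that the positive end is degenerate.

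Fix a geodesic $(\beta_i)_{i\in I}$ in $\CC(S)$. If both ends are degenerate, take $I=\Z$ and let the geodesic run from $\lambda^-$ to $\lambda^+$. Otherwise take $I=\N$ and let it run from a point of $P$ to $\lambda^+$. In both cases it lies within $C$ of $P$. For $u=(\beta,U)\in\CC$, put $|u|=d(\beta,\beta_0)$.

\section{The Graph Metric}\label{graph}

\subsection{Hulls of Subsurface Groups}
For $u\in\CC$ put
\[
Q_u=\bigcup_{h\in H_u\setminus\{1\}}T(h).
\]
The closure of the union of the axes of $H_u$ contains every geodesic joining two fixed points of elements of $H_u$. So the sets $Q_u$ are uniformly quasiconvex. If $u$ and $u'$ are adjacent, then $H_u\cap H_{u'}\neq\{1\}$, and so $Q_u\cap Q_{u'}\neq\emptyset$.

Let $K$ be a large integer, to be fixed in Proposition \ref{morse}. Let $\VV_K$ be the set of vertices $(\beta,U)$ with $d(\beta,P)\le K$. It contains all vertices over the $\beta_i$.

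\begin{lemma}\label{peg}
For each $R$ there is $L$, independent of $K$, with the following property. Let $u\in\VV_K$ and $g\in G\setminus H_u$, and let $x_0$ be within $R$ of $Q_u$. Then there are $x\in\omega(x_0,g)$, an element $h\neq1$ with $d(x,hx)\le L$, and a vertex $w$ fixed by $h$. Moreover $w$ is joined to $u$ by a path in $\VV_K$ of length at most $CK$.
\end{lemma}

\begin{proof}
Write $u=(\beta,U)$, $H=H_u$ and $N=X/H$. The point $x_0$ is within $R$ of $T(h_0)$ for some $h_0\in H$. If $|h_0|\le1$, take $x=x_0$, $h=h_0$ and $w=u$. Otherwise $x_0$ is within $R+C$ of the axis of $h_0$.

Let $\Delta'$ consist of the closed geodesics of $N$ that represent the boundary of the compact surface $U/H$. Add the closed geodesic covered by the axis of $h_0$, and perturb to obtain a geodesic link $\Delta\supset\Delta'$. Since $M=S\times\R$, the manifold $N$ is the interior of a handlebody. Choose a handlebody $V\subset N$ that contains $\Delta$ in its interior and has product complement. Put $F=\partial V$; its genus is less than twice that of $S$.

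A compressing disc for $F$ in $V\setminus\Delta'$ would give a nontrivial free splitting of $H$ in which all boundary classes are elliptic. A surface group has no such splitting. By the loop theorem, $F$ is $\pi_1$-injective in $N\setminus\Delta'$, and hence in $N\setminus\Delta$. Let $\phi$ be given by Lemma \ref{wrap}.

No nonzero power of $g$ lies in $H$, so $\omega(x_0,g)$ projects to a proper line in $N$. Form a ray by going from $\Delta$ to the image of $x_0$ along a path of length at most $R+C$, and then following this line. The ray meets $\phi(F)$. So there is $z\in X$ that projects into $\phi(F)$ and lies within $R+C$ of some $x\in\omega(x_0,g)$. Through the image of $z$ passes the $\phi$-image of an essential loop of $F$, and this image has length at most $L_0$. If it is nontrivial in $H$, it gives the required $h$, with $w=u$.

Otherwise it lifts to a loop in the ball $B(z,L_0+1)$, and so do its approximations in $N\setminus\Delta$. These are essential in $N\setminus\Delta'$, so the ball meets the pre-image of $\Delta'$. Thus $z$ is within $C$ of the axis corresponding to a boundary line of $U$.

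Take a pleated surface $(S,\sigma)$ realizing $\beta$, and a point $q$ on this boundary line whose image is within $C$ of $z$. Let $h$ be a nontrivial element of least $\sigma$-displacement at $q$. It moves $x$ by at most $2R+C$, and it represents a curve $\gamma\in\Pi(\beta)$. Join $\beta$ to a nearest point of $P$, and that point to $\gamma$, by geodesics. By \eqref{near} and the quasiconvexity of $P$, this path has length at most $CK$ and stays within $K$ of $P$. Lift it vertically through $q$, starting at $u$.

By the collar lemma, $[q,hq]$ crosses at most $C$ lifts of $\gamma$. So the lifted path ends at a vertex of the tree dual to $\gamma$ that $h$ moves by at most $C$. Since $h$ is elliptic on that tree, it fixes a vertex $w$ within $C$ of this one.
\end{proof}

\begin{cor}\label{deep}
Fix $K$ and a compact set $E\subset M$. Then $|u|$ is bounded on the set of $u\in\VV_K$ for which the projection of $Q_u$ meets $E$.
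\end{cor}

\begin{proof}
Apply Lemma \ref{peg} at a point $x_0\in Q_u$ over $E$, with $g$ a conjugate of a fixed filling element. We can choose $g$ so that $d(x_0,gx_0)$ is bounded in terms of $E$. Then $x$ lies over a fixed compact set, so $h$ belongs to a finite set of conjugacy classes. The curve of $w$ does not cross the geodesic of $h$ in $S$. Hence $|w|$ is bounded, and so is $|u|$.
\end{proof}

\subsection{The Sweepout}
For $i\in I$ let $f_i:\til S\to X$ be a pleated surface along $\beta_{i-1}\cup\beta_i$. If $I=\N$, use $\beta_0$ alone for $f_0$. Parametrize $f_i$, by a homeomorphism isotopic to the identity, so that the geodesics of these curves in the fixed metric correspond to their geodesics in the pleated metric.

Define $f:\til S\times\R\to X$ on $\til S\times[i,i+1]$ to be the geodesic homotopy from $f_i$ to $f_{i+1}$. If $I=\N$, extend $f$ equivariantly so that it covers the identity of $S\times(-\infty,-1]$.

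For $u=(\beta_i,U)$ we call $U\times[i,i+1]$ the \emph{cell} of $u$, and $i$ its \emph{level}. Distinct cells that meet correspond to adjacent vertices of $\CC$. By Lemma \ref{pleat} and quasiconvexity,
\begin{equation}\label{cell}
\text{the image of the cell of $u$ lies within $C$ of $Q_u$.}
\end{equation}
By Corollary \ref{deep} and Proposition \ref{ends}, $f$ descends to a proper homotopy equivalence $S\times\R\to M$ that preserves the ends. So $f$ is proper and has degree one.

For $E\subset X$ let $V(E)$ be the set of vertices $(\beta_i,U)$ such that $f_i(U)$ or $f_{i+1}(U)$ meets $E$. If $b$ is a boundary line of $U$, then $f(b\times[i,i+1])=f_i(b)$. So $V(E)$ contains every vertex for which the boundary of the cell meets $f^{-1}(E)$.

\medskip
\noindent\textbf{A non-degenerate end:} Suppose that $I=\N$. Then $\bigcup_uQ_u$ projects into $S\times[-t,\infty)$ for some $t$. This is clear for the axes, and hence for $T(h)$ with $|h|\ge1$. A set $T(h)$ with $|h|<1$ that goes far down the negative end must cross a fixed compact surface. This happens for only finitely many conjugacy classes, and each has compact projection.

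We shall take pre-images under $f$ only of sets within a fixed distance of $\bigcup_uQ_u$. These pre-images lie in $\til S\times[-t_*,\infty)$ for a fixed $t_*$. We enlarge the cells of level $0$ to $U\times[-t_*,1]$, and we include $(\beta_0,U)$ in $V(E)$ also when $f(U\times[-t_*,0])$ meets $E$. Since $G$ acts properly and cocompactly on $\til S\times[-t_*,0]$, statement \eqref{cell} remains true. For the same reason, a set $E$ of bounded diameter gains only boundedly many vertices in $V(E)$.

\begin{lemma}\label{cluster}
Let $E\subset X$ have diameter at most $\ep/2$. For each $i$, the vertices of $V(E)$ of level $i$ lie in a union of at most $C$ subsets of $\CC$ of diameter at most $C$.
\end{lemma}

\begin{proof}
Let $\phi:(\til S,\sigma)\to X$ be $f_i$ or $f_{i+1}$. Cover the $\ep$-thick part of $(S,\sigma)$ by a bounded number of discs of diameter $\ep/2$. Let $q,q'\in\phi^{-1}(E)$.

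Suppose that $q$ and $q'$ project to the same disc. Then $d(q',gq)\le\ep/2$ for some $g$, and $g$ moves $\phi(q)$ by at most $\ep$. So $g$ commutes with every element that moves $q$ by at most $L_0$. If $q$ is $\ep_0$-thick, this forces $g=1$. Otherwise $g$ preserves the lifted component of the $\ep_0$-thin part that contains $q$.

Suppose next that $q$ and $q'$ project to the same component of the $\ep$-thin part. The short elements at $q$ and $q'$ move $\phi(q)$ by at most $\ep$ and $2\ep$ respectively, so they commute. Hence $q$ and $q'$ lie in the same lifted component.

Thus $\phi^{-1}(E)$ is covered by boundedly many sets $D$, each the $1$-neighborhood of a point or of a lifted component of the $\ep_0$-thin part. For each $D$ choose a short curve $\gamma$, taking the core in the second case. By the collar lemma, the vertices over $\gamma$ whose regions meet $D$ form a set of diameter at most $C$. By \eqref{near}, $d(\beta_i,\gamma)\le C$. So if $U$ meets $D$, a vertical lift through a point of $U\cap D$ joins $(\beta_i,U)$ to that set by a path of length at most $C$.
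\end{proof}

\subsection{Neighboring Hulls}
Let $u,u'\in\VV_K$, $x\in Q_u$ and $x'\in Q_{u'}$. The geodesic $[x,x']$ lies within $C$ of the union of $Q_u$, $Q_{u'}$ and the axes of $G$. Since $f$ is onto, \eqref{cell} gives a constant $C_0$, independent of $K$, such that each point of $[x,x']$ is within $C_0$ of $Q_y$ for some $y\in\VV_K$.

Let $\GG_K$ be the graph with vertex set $\VV_K$ in which $u$ and $u'$ are adjacent when $d(Q_u,Q_{u'})\le2C_0+1$. Denote its metric by $d_K$. An edge of $\CC$ between vertices of $\VV_K$ is an edge of $\GG_K$. Following a shortest geodesic between two hulls gives
\begin{equation}\label{dK}
d_K(u,u')\le d(Q_u,Q_{u'})+C .
\end{equation}

Let $\Gamma(u,u')$ be spanned by the vertices $y$ such that $Q_y$ comes within $C_0$ of some geodesic from $Q_u$ to $Q_{u'}$. Triangles in $X$ are thin and the hulls are uniformly quasiconvex. Together with \eqref{dK}, this verifies the hypotheses of Lemma \ref{guess} with a constant independent of $K$. So $\GG_K$ is $\delta_1$-hyperbolic with $\delta_1$ independent of $K$, and $\Gamma(u,u')$ lies within $C$ of every geodesic from $u$ to $u'$.

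Vertices that are adjacent in $\GG_K$ may be arbitrarily far apart in $\CC$. The next proposition controls the geodesic of $\CC$ between them.

\begin{prop}\label{adjacent}
Let $u,u'$ be adjacent in $\GG_K$. Then either $d_\CC(u,u')\le C$, or there are a point $x\in X$, nontrivial elements $h,h'$ that move $x$ by at most $C$, and vertices $w,w'$ fixed by $h,h'$ respectively, with the following properties.
\begin{enumerate}
\item There are paths of $\CC$ in $\VV_K$, of length at most $CK$, from $u$ to $w$ and from $u'$ to $w'$.
\item Put $\omega=\omega(x,h)$ and $\omega'=\omega(x,h')$. Every vertex of a geodesic $[w,w']\subset\CC$ lies within $C$ of $\{w,w'\}\cup V(\omega)\cup V(\omega')$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $x_0\in Q_u$ within $2C_0+2$ of $Q_{u'}$. Say $x_0\in T(g)$ with $g\in H_u\setminus\{1\}$. If $g\in H_{u'}$, then $d_\CC(u,u')\le C$ by Lemma \ref{acyl}. Otherwise apply Lemma \ref{peg} to $u'$. It gives $h'$, $w'$ and a point $x_1\in\omega(x_0,g)\subset Q_u$ that $h'$ moves by at most $C$.

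If $h'\in H_u$, put $x=x_1$, $h=h'$ and $w=u$. Otherwise apply Lemma \ref{peg} to $u$ and $\omega(x_1,h')$ to obtain $x$, $h$ and $w$. In both cases $h$ and $h'$ move $x$ by at most $C$, and (1) holds. Note that $\omega$ lies within $C$ of $Q_w$, and $\omega'$ within $C$ of $Q_{w'}$.

The segment $[x,hx]$ is a union of boundedly many sets of diameter $\ep/2$. By Lemma \ref{cluster} there are a constant $c$ and a set $Z\subset V(\omega)$, with at most $C$ vertices of each level, such that $V(\omega)$ lies within $c$ of $\langle h\rangle Z$. Choose $Z'\subset V(\omega')$ in the same way. Put
\[
A=\{y:(y|w')_w>C_1\},\qquad A'=\{y:(y|w)_{w'}>C_1\}.
\]
By Lemma \ref{acyl}, applied to the powers of $h$, we can choose the constant $C_1$ so that the $c$-neighborhood of $A$ contains at most one point of each $\langle h\rangle$-orbit. We arrange the same for $A'$ and $h'$. We may assume $d(w,w')>2C_1+2$, so that the complements of $A$ and $A'$ are disjoint.

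Only finitely many cells meet the compact set $f^{-1}(x)$. So for large $n$, the vertices whose cells meet $f^{-1}(h^nx)$ all lie outside $A$, and those whose cells meet $f^{-1}(h'^{\,n}x)$ all lie outside $A'$. Apply Lemma \ref{lift} to an arc in $\omega\cup\omega'$ from $h^nx$ to $h'^{\,n}x$. The resulting continuum meets more than one cell, so it meets the boundary of every cell that it meets. We obtain an edge path in $V(\omega)\cup V(\omega')$ that starts outside $A$ and ends outside $A'$. After passing to a subpath, we may assume that its interior vertices lie in $A\cap A'$.

Move each vertex of this path a distance at most $c$ into $\langle h\rangle Z\cup\langle h'\rangle Z'$, and erase loops. The result is a sequence of distinct vertices $y_0,\dots,y_l$ with steps of length at most $2c+1$. By the choice of $C_1$, it has at most $C$ terms of each level. Since $(\beta_i)$ is a geodesic, a ball of radius $\rho$ in $\CC$ meets at most $2\rho+1$ levels. So the sequence has linear growth in every ball.

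Finally, $(y_0|w')_w$ and $(y_l|w)_{w'}$ are at most $C_1+c$. Hence $(y_0|y_l)_m\le C$ for each $m\in[w,w']$ that is not within $C$ of an end-point. Lemma \ref{growth} gives (2).
\end{proof}

\begin{cor}\label{bounded}
Fix $K$. For each $n$ there is $n'$ such that if $u,u'$ are adjacent in $\GG_K$ and $|u|\le n$, then $|u'|\le n'$.
\end{cor}

\begin{proof}
Use the notation of Proposition \ref{adjacent}. If $u,u'$ or $w,w'$ are at bounded distance in $\CC$, there is nothing to prove. Otherwise (2) gives a vertex of $V(\omega)\cup V(\omega')$ within $C$ of $w$. Its level is bounded in terms of $n$ and $K$. So $\omega\cup\omega'$ meets the image of a fixed cocompact part of the sweepout.

The projection of $\omega\cup\omega'$ to $M$ has diameter at most $C$. Hence $x$ lies over a fixed compact set, and $h'$ belongs to a finite set of conjugacy classes. As in Corollary \ref{deep}, this bounds $|w'|$ and $|u'|$.
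\end{proof}

\subsection{Vertical Rays}
For $p\in\til S$, let $v(i)$, $i\in I$, be a vertical lift of $(\beta_i)$ through $p$. It is a geodesic in $\CC$ and a path in $\GG_K$.

\begin{prop}\label{morse}
There are $K$ and $D$ such that, for all $p$ and all $a\le b$ in $I$, every geodesic of $\GG_K$ from $v(a)$ to $v(b)$ lies within $D$ of $v([a,b])$.
\end{prop}

\begin{proof}
We first show that there is $C_2$ such that the following holds for all large $K$.
\begin{itemize}
\item[$(*)$] Let $a\le s\le b$. Every path in $\GG_K$ from $v(a)$ to $v(b)$ of length at most $K^2$ passes within $d_K$-distance $C_2K$ of $v(s)$.
\end{itemize}
Replace each edge of the path by a path in $\CC$, using Proposition \ref{adjacent}. We use either a geodesic of length at most $C$, or the two paths in (1) together with $[w,w']$. The result consists of at most $CK^3$ geodesic segments. Since $v$ is a geodesic of $\CC$, the vertex $v(s)$ lies within $C\log K$ of one of them.

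By Proposition \ref{adjacent}, $v(s)$ is then within $\CC$-distance $C\log K$ of a vertex $y$ of one of two kinds. Either $y$ is on the original path or on one of the paths in (1), or $y$ belongs to one of the sets $V(\omega)$, $V(\omega')$. In the second case $Q_y$ comes within $C$ of $Q_w$ or $Q_{w'}$, by \eqref{cell}. So in both cases, by \eqref{dK} and (1), $y$ is within $d_K$-distance $CK$ of the original path. For large $K$, a geodesic of $\CC$ from $v(s)$ to $y$ stays in $\VV_K$, because its length is at most $C\log K$. This proves $(*)$.

Fix $K$ so large that $(*)$ holds and $8(C_2K+\delta_1+1)\le K^2$. We claim that $v([a,b])$ lies within $C_2K$ of every $\GG_K$-geodesic $\gamma$ from $v(a)$ to $v(b)$. Use induction on $b-a$. Let $r$ be the largest distance from a vertex $v(s)$, $a\le s\le b$, to $\gamma$, and let $s$ realize it. By the inductive hypothesis and thinness of triangles, $r\le C_2K+\delta_1+1$.

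Go backward and forward along $v$ from $s$, until the $d_K$-distance from $v(s)$ first equals $2r$ or an end-point is reached. Call the resulting indices $s_-$ and $s_+$. Join $v(s_-)$ and $v(s_+)$ to $\gamma$ by shortest paths, and connect these along $\gamma$. This gives a path of length at most $8r\le K^2$ that stays at distance at least $r$ from $v(s)$. By $(*)$, $r\le C_2K$, as claimed.

Now let $y\in\gamma$. Every $v(s)$ is within $C_2K$ of the part of $\gamma$ before $y$ or of the part after $y$. Some pair of equal or consecutive vertices of $v$ realizes both alternatives. So $y$ lies within $3C_2K+1$ of $v([a,b])$.
\end{proof}

\begin{theorem}\label{vertical}
For each compact $E\subset M$ there is $t_0$ such that, for all $p\in\til S$ and all $t,t'\ge t_0$, the geodesic $[f(p,t),f(p,t')]$ projects into $M\setminus E$. If the negative end is degenerate, the same holds for $t,t'\le-t_0$.
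\end{theorem}

\begin{proof}
Fix $K$ as in Proposition \ref{morse}. Let $a\le b$ be the integer parts of $t$ and $t'$. By \eqref{cell}, each point of the geodesic is within $C$ of $Q_y$ for some $y\in\Gamma(v(a),v(b))$. By Proposition \ref{morse}, $y$ is within $d_K$-distance $D+C$ of some $v(s)$ with $a\le s\le b$.

Suppose that the point lies over $E$. Then $|y|$ is bounded in terms of $E$, by Corollary \ref{deep}. Applying Corollary \ref{bounded} at most $D+C$ times bounds $|v(s)|=|s|$. This is impossible when $t_0$ is large.
\end{proof}

\section{Cannon-Thurston Maps}\label{ct}

\subsection{Ladders and Existence}
By Theorem \ref{vertical}, $f(p,t)$ converges as $t\to\infty$, uniformly in $p$, to a point $e^+(p)\in\partial X$. Every geodesic ray to $e^+(p)$ exits the positive end of $M$. If the negative end is degenerate, define $e^-$ in the same way and put $J=[-\infty,\infty]$. Otherwise omit $e^-$ from what follows, and put $J=[-t_*,\infty]$. Here we take $t_*$ so large that $\til S\times J$ contains the pre-image of every geodesic joining two points of $\iota(\til S)$.

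Thus $f$ extends continuously to $\til S\times J$. For $B\subset\til S$, define the \emph{ladder} $\LL(B)=f(B\times J)\subset\overline X$.

\begin{lemma}\label{ladder}
\leavevmode
\begin{enumerate}
\item The visual diameter of $\LL(\{p\})\cup\{\iota(p)\}$ tends to zero as $p$ leaves compact subsets of $\til S$.
\item Let $m\subset\til S$ be a bi-infinite geodesic. If $p$ and $q$ are on opposite sides of $m$ and at distance more than $C$ from it, then $[\iota(p),\iota(q)]$ meets $\LL(m)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Theorem \ref{vertical}, the parts of $\LL(\{p\})$ with $|t|\ge t_0$ have uniformly small visual diameter when $t_0$ is large. The remaining part lies within bounded distance of $\iota(p)$, which leaves compact subsets of $X$.

(2) By properness and equivariance, $f^{-1}(\iota(p))\subset B(p,C)\times\R$ for every $p$. The continuum given by Lemma \ref{lift} therefore crosses $m\times J$.
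\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
Fix a filling closed geodesic on $S$, and let $p_0=\iota^{-1}(o)$. For $\xi\in S^1$, the ray $[p_0,\xi)$ crosses infinitely many lifts $m_n$ of this geodesic transversely. Let $D_n$ be the half-plane beyond $m_n$. Its closure is a neighborhood of $\xi$ in $\til S\cup S^1$.

The lines $\iota(m_n)$ are uniform quasigeodesics that leave compact subsets of $X$, so their visual diameters tend to zero. By Lemma \ref{ladder}(1), the sets $\LL(m_n)\cup\iota(m_n)$ also leave compact subsets of $X$, and their visual diameters tend to zero.

Let $p\in D_n$, with $n$ large. Either $p$ is within $C$ of $m_n$, or $[o,\iota(p)]$ meets $\LL(m_n)$ by Lemma \ref{ladder}(2). In the second case the part of this geodesic beyond the meeting point is far from $o$, and so it has small visual diameter. Hence $\diam\iota(D_n)\to0$. This gives the continuous extension at $\xi$.
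\end{proof}

Denote the boundary map by $\partial\iota$. It takes the fixed points of each nontrivial element of $G$ to the two end-points of its axis in $X$.

\subsection{Leaves are Collapsed}

\begin{prop}\label{forward}
Let $\ell\subset\til S$ be a lifted leaf of $\lambda^+$. Then both end-points of $\ell$ are mapped by $\partial\iota$ to $e^+(p)$, for every $p\in\ell$. The same holds for $\lambda^-$ and $e^-$.
\end{prop}

\begin{proof}
Choose lifts $b_i$ of $\beta_i$ converging to $\ell$, and points $p_i\in b_i$ converging to $p$. Then $f(p_i,i)\to e^+(p)$. The point $f(p_i,i)$ lies on the axis $f_i(b_i)$, whose end-points are the images under $\partial\iota$ of those of $b_i$. These axes leave compact subsets of $X$ by Proposition \ref{ends}, so their visual diameters tend to zero. The result follows from the continuity of $\partial\iota$.
\end{proof}

The sides of a complementary polygon are leaves, so its vertices are identified as well.

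\subsection{Point Pre-images}\label{fibers}

\begin{proof}[Proof of Theorem \ref{main}(2) and (3)]
Let $\xi\neq\eta$ and $\partial\iota(\xi)=\partial\iota(\eta)=z$. Let $m$ be a geodesic separating $\xi$ from $\eta$. Choose $p_n\to\xi$ and $q_n\to\eta$ in $\til S$. The geodesics $[\iota(p_n),\iota(q_n)]$ converge to $z$, and they meet $\LL(m)$ for large $n$. So $z$ lies in the closure of $\LL(m)$. By Lemma \ref{ladder}(1),
\begin{equation}\label{three}
z\in\partial\iota(\partial m)\cup e^+(m)\cup e^-(m).
\end{equation}

Every open arc of $S^1$ contains both fixed points of some nontrivial element. So $(\partial\iota)^{-1}(z)$ has empty interior, and we can choose $m$ with both end-points outside it. By \eqref{three}, $z$ is in the image of $e^+$ or of $e^-$. Say it is in the image of $e^+$. Then rays to $z$ exit the positive end. It follows that $z$ is not in the image of $e^-$. It also follows that $z$ is not fixed by a nontrivial element of $G$, since a ray to a fixed point is asymptotic to an axis.

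Suppose that the geodesic $(\xi,\eta)$ crosses a lifted leaf $\ell$ of $\lambda^+$. Leaves of $\lambda^+$ are recurrent and not closed, so $(\xi,\eta)$ also crosses $g\ell$ for some $g\neq1$. Apply \eqref{three} to $\ell$ and to $g\ell$. By Proposition \ref{forward}, the end-points of both leaves map to $z$. Thus $gz=z$, a contradiction.

So $(\xi,\eta)$ crosses no leaf of $\lambda^+$. Since $\lambda^+$ is filling, $(\xi,\eta)$ is a leaf or a diagonal of a complementary polygon. Together with Proposition \ref{forward}, this proves (3).

We have also shown that the leaves and diagonals of $\lambda^+$ are exactly the geodesics whose end-points have a common image that is reached by a ray exiting the positive end. So $\lambda^+$ does not depend on the choices made in Proposition \ref{ends}. The same holds for $\lambda^-$, and (2) follows.
\end{proof}

\subsection{Application: Rigidity}

\begin{cor}\label{rigid}
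Let $M$ be as in Theorem \ref{main}. The limit set of $G$ in $\partial X$ is locally connected. It is equivariantly homeomorphic to the limit set of a Kleinian surface group with the same ending laminations.
\end{cor}

\begin{proof}
The limit set is $\partial\iota(S^1)$, a continuous image of a circle. Any one minimal filling lamination, or any two distinct ones, are the ending laminations of a Kleinian surface group without parabolics \cite{Ohs}. If there are no laminations, take a Fuchsian group. By Theorems \ref{mj} and \ref{main}, the two limit sets are quotients of $S^1$ by the same equivalence relation.
\end{proof}

\subsection{Examples}\label{examples}
The following is an elementary case of the Margulis lemmas under an entropy bound studied in \cite{BCGS}.

\begin{lemma}\label{entropy}
If $G$ has finite critical exponent on $X$, then $M$ satisfies the Margulis condition.
\end{lemma}

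\begin{proof}
Non-commuting elements $g,h\in G$ form a basis of a free group. Suppose that they move $x$ by at most $L$ and $\ep$ respectively. The elements $gh^j$ with $0\le j\le L/\ep$ freely generate a semigroup, and each moves $x$ by at most $2L$. So the critical exponent is at least $\log(L/\ep)/2L$. This bounds $\ep$ from below.
\end{proof}

A lower bound on Ricci curvature gives a finite critical exponent, by volume comparison. The next example shows that Theorem \ref{main} covers more than this.

\begin{example}\label{tunnel}
Take a closed fibered hyperbolic $3$-manifold, and a closed geodesic that has nonzero intersection number with the fiber. Maximal cyclic subgroups are separable \cite{Lon}, so after passing to a finite cover we may assume that the geodesic has an embedded tube of radius $3$. In the infinite cyclic cover $S\times\R$, it lifts to a proper line with such a tube. The metric on this tube is $dr^2+\sinh^2r\,d\theta^2+\cosh^2r\,dt^2$.

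Choose $0<c\le1$ and a smooth function $\psi\ge0$ that vanishes on $[0,1/2]$, equals $\cosh r$ for $r\ge2$, and satisfies $\psi''\ge c\psi$ and $\psi'\ge c\psi$. This is possible because the tangent line to $\cosh$ at $2$ meets the horizontal axis to the right of $1/2$. Choose a smooth function $\eta:\R\to(0,1]$ that equals $1/(|t|\log|t|)$ for large $|t|$. Replace the metric on the tube by
\[
dr^2+\sinh^2r\,d\theta^2+\varphi^2dt^2,\qquad \varphi(r,t)=\eta(t)\cosh r+(1-\eta(t))\psi(r).
\]
The curvature operator is diagonal, with sectional curvatures $-1$, $-\varphi_{rr}/\varphi$ and $-\varphi_r\coth r/\varphi$. All three are at most $-c$. The metric is complete, since $\varphi\ge\eta$ and $\int\eta$ diverges at both ends.

An essential loop either stays outside the region $r<2$, where the metric was changed, or crosses the region $2\le r\le3$. So the injectivity radius is bounded below, and there are no parabolics. After rescaling, Theorem \ref{main} applies.

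The point of the core with parameter $t$ is within $\log\log|t|+C$ of a base point. Fix an essential loop based on the core. Its translates by the powers of the deck transformation that preserve the core have bounded length. They represent distinct conjugacy classes, since the monodromy is pseudo-Anosov. Hence both ends are degenerate, and the number of orbit points in a ball of radius $R$ grows at least doubly exponentially in $R$. An equivariant quasi-isometry preserves finiteness of the critical exponent. So $X$ is not equivariantly quasi-isometric to any manifold with curvature bounded below on which $G$ acts properly.
\end{example}

\end{document}
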